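# The stochastic Navier–Stokes equations need not have probabilistically strong Leray solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Compactness methods give Leray solutions of the three-dimensional stochastic Navier–Stokes equations only as martingale solutions. It has been open whether one can always find a Leray solution adapted to the noise. We show that one cannot, in the class of forces for which Leray's theory is formulated. For every smooth initial datum and every nonzero, spatially smooth, additive Wiener noise on $\mathbb R^3$, there is a dense set of deterministic forces for which no Leray solution is adapted to the noise, even locally in time. Given the entire noise path, every martingale Leray solution still has an atomless law. Among finite-dimensional Lévy noises, the only exceptions are the compound Poisson processes with drift.

## 1. Introduction

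We consider
$$du=\big(\Delta u-\mathcal P(u\cdot\nabla u)+\mathcal Pf\big)\,dt+dL,\qquad u(0)=u_0,\qquad (t,x)\in[0,1]\times\mathbb R^3. \tag{1.1}$$
Here $\mathcal P$ is the Leray projection, $H^s_\sigma$ is the space of divergence-free $H^s$ fields, and $H=H^0_\sigma$. Throughout, $u_0\in H^6_\sigma$, the force $f\in L^1_tL^2_x$ is deterministic, and $L$ is an $H^6_\sigma$-valued Lévy process with Lévy measure $\nu$.

### Previous results

Bensoussan and Temam [BT] constructed solutions that are measurable functions of the noise but are not known to be adapted. Martingale solutions were constructed by Flandoli and Gątarek [FG], for Lévy noise by Motyl [M], and for nonhomogeneous fluids with Lévy noise by Chen, Wang and Wang [CWW]. The last authors explain that they pursue martingale solutions because no global strong solutions are known in three dimensions. The existence of probabilistically strong solutions is posed as an open problem in [F, p. 84].

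Two positive results are known, both outside the Leray class. Hofmanová, Zhu and Zhu [HZZ1] obtained adapted distributional solutions by convex integration. Gess and Lasarzik [GL] obtained adapted measure-valued solutions.

Inside the Leray class, non-uniqueness is known with a force [ABC1], with force and noise [BJLZ, HZZ2], and without force [HWY, HQSZ]. Non-uniqueness does not exclude an adapted choice of solution. To exclude one, all solutions must be controlled.

### Results

Put $Z=u_0+L$ and $w=u-Z$. We call $u$ a **Leray path** on $[0,\tau]$ if $w\in C_{\rm weak}([0,\tau];H)\cap L^2(0,\tau;H^1)$, $w(0)=0$, equation (1.1) holds in distributions, and
$$\tfrac12\|w(t)\|_2^2+\int_s^t\|\nabla w\|_2^2\le\tfrac12\|w(s)\|_2^2+\int_s^t\langle f+\Delta Z-u\cdot\nabla Z,w\rangle \tag{1.2}$$
for $s=0$ and almost every $s$, and all $t\in(s,\tau]$. This is Leray's strong energy inequality in its pathwise form.

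A **martingale Leray solution** consists of a filtered probability space, a Lévy process $L$ for that filtration with the given law, a stopping time $\tau\in(0,1]$, and an adapted process $u$ that is a.s. a Leray path on $[0,\tau]$. We freeze $w$ after $\tau$ and regard it as an element of $C([0,1];H^{-1})$. The solution is *global* if $\tau=1$. It is *strong* if it is adapted to the augmented filtration of $L$. Global martingale Leray solutions always exist (Section 8).

Our assumption on the noise is the following.

**(N)** Either the Gaussian part of $L$ is nonzero, or there are $x_0,\xi\in\mathbb R^3$ and $c>0$ such that $\nu\{J:|\xi\cdot J(x_0)|\ge c\|J\|_{H^6}\}=\infty$.

**Theorem 1.** *Let $u_0\in H^6_\sigma$ and assume (N). There is a deterministic force $f$, smooth for $t>0$ and with bounded support, such that*
$$f\in L^a_tL^b_x\quad\text{for all }a,b\in[1,\infty]\text{ with }\tfrac2a+\tfrac3b>3,$$
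*and with the following property. For every martingale Leray solution and every $t>0$, the conditional law of $w|_{[0,t]}$ given the whole path of $L$ is almost surely atomless. In particular, there is no strong Leray solution, local or global.*

*Such forces are dense in $L^1_tL^2_x$ and in $L^2_tH^{-1}_x$.*

**Corollary 2.** *Let $L$ take values in a finite-dimensional subspace of $H^6_\sigma$. Then (1.1) has a global strong Leray solution for every $f\in L^1_tL^2_x$ if and only if $L$ is a compound Poisson process plus a drift.*

For the forces of Theorem 1, no sequence of approximations adapted to the noise can converge in probability to a Leray solution. This includes Galerkin, mollified and numerical approximations.

The range of exponents cannot be closed. Our force lies in $L^a_tL^2_x$ for all $a<4/3$, whereas for $f\in L^{4/3}_tL^2_x$ Picard iteration in $L^4_t\dot H^1_x$ gives a local strong solution.

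The theorem concerns constant density, additive noise and the whole space. Its force is unbounded near $t=0$, as in [ABC1]. We do not settle the case $f=0$.

### Method

As in Tsirelson's example [Ts], the force consists of infinitely many stages accumulating at $t=0$. Each stage does three things.

1. It lets every Leray solution become small and regular, while preserving one number left by the previous stage.
2. It lets the noise perturb this number, and applies a Chebyshev polynomial of very high degree.
3. It writes the result into the flow at a larger scale.

Two solutions carrying different numbers then keep doing so under a common noise, outside events of summable probability. Two-point separation is also the mechanism in the recent counterexamples for SDEs of Hess-Childs and Rowan [HR].

The main work is to show that a force fixed in advance, of arbitrarily small norm, can make the fluid evaluate such a polynomial of its own unknown velocity. The view of a fluid as a circuit of gates is due to Tao [Ta]. Apart from standard Navier–Stokes theory, we use only the following result, which builds on Vishik's unstable vortex.

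**Theorem A** ([ABC1]; see [ABC2, Theorem 2.1 and the sentence after it]). *There is a divergence-free $\bar U\in C_c^\infty(\mathbb R^3)$ such that the operator*
$$v\mapsto\tfrac12(1+x\cdot\nabla)v+\Delta v-\mathcal P(\bar U\cdot\nabla v+v\cdot\nabla\bar U)$$
*on the complexification of $H$ has an eigenvalue with real part at least $10$.*

## 2. Frames and gates

Write $B(a,b)=\frac12\mathcal P\operatorname{div}(a\otimes b+b\otimes a)$. Let $E=H\cap C_0$, with norm $\|\cdot\|_2+\|\cdot\|_\infty$, and let $E_p=H\cap L^p$. The exponent $p\in(3,4]$ is fixed in Section 4, and $\gamma=1-3/p$. The symbol $|L|$ denotes the supremum of $\|L_t-L_s\|_{H^6}$ over the time interval under discussion. In pathwise estimates we assume $|L|\le1$.

A **frame** is a pair $(y,r)$ with $r>0$. The **view** of a field $a$ in this frame is $r\,a(y+r\,\cdot)$, and time is measured in units of $r^2$. The equation is invariant under this change, and the $L^b$ norm is multiplied by $r^{1-3/b}$. The view of $u-u_0$ is called the **deviation**.

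For $0<\kappa\le\frac12$, let $\|f\|_\kappa$ be the supremum of the $L^a_tL^b_x$ norms over $2/a+3/b\ge3+\kappa$. Rescaling a force to a frame of scale $r\le1$ multiplies this norm by at most $r^\kappa$. The norm $\|f\|_{1/2}$ controls those of $L^1_tL^2_x$ and $L^2_tH^{-1}_x$.

We use three standard facts (see [LR]). The noise is handled by subtracting $L$. The first two follow from Duhamel's formula, the tame product estimate, and
$$\|e^{t\Delta}\mathcal P\operatorname{div}F\|_b\le Ct^{-\frac12-\frac32(\frac1a-\frac1b)}\|F\|_a,\qquad 1\le a\le b\le\infty. \tag{2.1}$$

**(F1)** For a smooth compactly supported force and $a\in H^4_\sigma$, there is a unique local *regular* solution, meaning one bounded in $H^4$. It is measurable in $(a,L)$. It persists while its supremum norm is bounded, with an $H^4$ bound depending only on that bound, the time, the force and $\|a\|_{H^4}$. For $a$ in a bounded set and small $t$, the unforced solution satisfies $\|z(t)-a\|_{H^3}\le C(\sqrt t+|L|)$. Here and below, *unforced* means $f=0$, with the noise retained.

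**(F2)** In a frame of scale $\ell\le1$, put $\omega=\ell+\ell^{-1/2}|L|$. If the initial deviation has $E_p$ norm at most $\eta$, and $\eta+\omega$ is small, then the unforced solution exists for any prescribed bounded frame time. Its deviation is $O(\eta+\omega)$ in $E_p$, and also in $H^4$ at frame times bounded away from zero. Indeed, in this frame $u_0$ is $O(\ell)$ in $W^{4,\infty}$, the residual $\Delta u_0-B(u_0,u_0)$ is $O(\ell^{3/2})$ in $H^4$, and the noise is $O(\omega)$ in $H^6$.

**(F3)** If (1.2) holds from time $s$, the Leray path agrees after $s$ with any energy-class solution that has the same value at $s$ and is bounded in $L^p$.

A **gate** is a triple $g=(U,T,R)$, where $T\ge0$, the field $U\in C_c^\infty((0,T)\times\mathbb R^3)$ is divergence free, and $Rv=\lambda v(y+\lambda\,\cdot)$. To run it in a frame, apply the force $\partial_tU-\Delta U+U\cdot\nabla U$ for time $T$, then change the frame by $R$. This multiplies the scale by $\lambda=\lambda_g$. Concatenations and rotated copies of gates are gates.

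Let $z$ be an unforced solution and write $u=z+U+v$. Then
$$\partial_tv=\Delta v-2B(U,v+z)-B(v,v+2z).$$
Let $\|z\|$ denote the norm in $L^\infty(0,T;L^p+L^\infty)$. We have $\|v\otimes z\|_{L^2\cap L^p}\le C\|v\|_E\|z\|$. By (2.1) and the implicit function theorem, $\Phi_g(v(0),z)=Rv(T)$ is an analytic $E$-valued map near $(0,0)$, and $\sup_t\|v(t)\|_E\le C(\|v(0)\|_E+\|z\|)$. Writing $\Phi_g(v)=\Phi_g(v,0)$, we get
$$\begin{aligned}\Phi_g(v,z)&=\Phi_g(v)+K_gz+O\big(\|z\|(\|v\|_E+\|z\|)\big),\\ \Phi_g(v)&=S_gv+Q_g(v)+O(\|v\|_E^3),\end{aligned}\tag{2.2}$$
with $K_g,S_g$ linear and $Q_g$ quadratic.

The **linear part** $S_g$ is the propagator of $\partial_tv=\Delta v-2B(U,v)$, followed by $R$. It is bounded on $H$, and maps $H$ into every $H^s$ if $T>0$. With $S_g^0=Re^{T\Delta}$, linearity gives
$$K_g(e^{t\Delta}b)=(S_g-S_g^0)b. \tag{2.3}$$
Taking $z$ to start from $u_0$ and using (F2), we also see that
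$$\text{a gate sends a small deviation }v\text{ to }\Phi_g(v)+O(\omega)\text{ in }E. \tag{2.4}$$

**Lemma 3.** *Suppose $\|S_g^j\|_{E\to E}\le C\Lambda^j$ with $\Lambda\ne1$. Let $v_{j+1}=\Phi_g(v_j)+e_j$ for $j<k$, where $\|v_0\|_E+\sum_j\Lambda^{-j}\|e_j\|_E\le\alpha$. Let $v_j^{\rm lin}$ solve the same recursion with $S_g$ in place of $\Phi_g$. If $\alpha\max(1,\Lambda^k)$ is below a threshold depending only on $g$ and $\Lambda$, then for $j\le k$,*
$$\|v_j\|_E\le C\alpha\Lambda^j,\qquad\|v_j-v_j^{\rm lin}\|_E\le C\alpha^2\Lambda^j\max(1,\Lambda^j).$$

*Proof.* Use induction in the identity
$$v_j-v_j^{\rm lin}=\sum_{i<j}S_g^{j-1-i}\big(\Phi_g(v_i)-S_gv_i\big) \tag{2.5}$$
and sum the geometric series. ∎

In applications, the bound on $e_j$ holds as long as $v_j$ is small. The same induction guarantees this.

## 3. Gates with one dominant direction

Define two Banach subspaces of $H$, each normed by the $L^2$ norm plus the infimum of the indicated $L^1$ norms.

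- $\mathcal L$ consists of the fields $\psi=\mathcal P\operatorname{div}F$ with $F\in L^1$ symmetric. Let $M(\psi)$ be the traceless part of $\int F$.
- $\mathcal L'$ consists of the fields $\varphi=\mathcal Ph$ with $h\in L^1$. Let $m(\varphi)=\int h$.

These identities are understood after Fourier transformation. The moments are determined by the behavior of $\hat\psi$ and $\hat\varphi$ at the origin.

Duhamel's formula and the compact support of $U$ show that $S_g-S_g^0$ is compact on $H$, maps $H$ into $\mathcal L$, and has an adjoint mapping $H$ into $\mathcal L'$. If $\lambda\ge1$, then $S_g^0$ has norm at most $\lambda^{-1/2}$ on $H$ and on $\mathcal L$, and $(S^0_g)^*$ has norm at most $\lambda$ on $\mathcal L'$. Fredholm theory and Neumann series give the following.

**(S)** In $|\zeta|>\lambda^{-1/2}$, the spectrum of $S_g$ consists of isolated eigenvalues of finite multiplicity, whose generalized eigenvectors lie in $\mathcal L$. For $|\zeta|>\lambda$, the generalized eigenvectors of $S_g^*$ lie in $\mathcal L'$.

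Let $G_t$ be the heat kernel. Put $R_\mu v=\mu v(\mu\,\cdot)$, $D_\mu=R_\mu e^{\mu^2\Delta}$ and $\Psi(M)=\mathcal P\operatorname{div}(MG_1)$. By dominated convergence,
$$\mu^3D_\mu\psi\to\Psi(M(\psi))\ \text{ in }H\quad(\mu\to\infty,\ \psi\in\mathcal L), \tag{3.1}$$
$$r^{-1}\langle\varphi,R_ra\rangle=\int h(x)\cdot a(rx)\,dx\to m(\varphi)\cdot a(0)\quad(r\to0,\ \varphi\in\mathcal L'). \tag{3.2}$$
The second limit is uniform for $a$ in bounded subsets of $H^4_\sigma$.

**Lemma 4.** *Let $\psi,\varphi\in H$ be nonzero. Each of the following can be achieved by a gate with $T=\lambda=1$ and arbitrarily small force:*

1. *$\langle\varphi,S_g\psi\rangle\ne0$;*
2. *$M(S_g\psi)\ne0$, if $\psi\in\mathcal L$;*
3. *$m(S_g^*\varphi)\ne0$, if $\varphi\in\mathcal L'$.*

*In (2) and (3) one can take $R=I$.*

*Proof.* Replace $U$ by $\varepsilon U$. It suffices to find a gate for which the derivative at $\varepsilon=0$ is nonzero. Suppose there is none, and concentrate $U$ at time $1/2$. Put $v=e^{\Delta/2}\psi\ne0$, and let $V$ range over divergence-free test fields.

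(1) Varying the translation in $R$ gives $\overline{\hat\varphi(k)}\cdot\widehat{B(V,v)}(k)=0$ for almost every $k$. By separability, this holds simultaneously for all $V$. Fix such a $k\ne0$ with $b=\overline{\hat\varphi(k)}\ne0$. Since $b\cdot k=0$, the field
$$e^{-ik\cdot x}\big[b\,(k\cdot v)+k\,(b\cdot v)\big]$$
is orthogonal to all $V$. It is therefore an $L^2$ gradient with values in a fixed complex plane. Almost every frequency lies outside that plane, so the field vanishes. Thus $k\cdot v\equiv0$ for a set of $k$ of positive measure, which contradicts $v\neq0$.

(2) Here $\int(V\otimes v+v\otimes V)$ is always a multiple of the identity. So $Av$ is a gradient for every traceless symmetric matrix $A$. For real $b\perp k$, the matrix $b\otimes\hat v(k)+\hat v(k)\otimes b$ is then a multiple of the identity. Its rank is at most two, so it vanishes, and $v=0$.

(3) With $\phi=e^{\Delta/2}\varphi$, the vanishing derivative is $\int(\nabla\phi+\nabla\phi^T)V$. Its $i$th component is $\int\partial_i\phi\cdot V$. Since $\partial_i\phi$ is divergence free, it vanishes, and $\varphi=0$. ∎

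For $\psi,\varphi\in H$, write $[\psi,\varphi]$ for the operator $v\mapsto\langle\varphi,v\rangle\psi$.

**Proposition 5.** *For every nonempty open interval $I\subset(-\frac12,3)$ there are a gate with $T>0$ and $\lambda\ge2$, a number $\Lambda=\lambda^\theta$ with $\theta\in I$, fields $\psi,\varphi$ with $\langle\varphi,\psi\rangle=1$, and $q<1$, such that*
$$\|\Lambda^{-j}S_g^j-[\psi,\varphi]\|\le Cq^j \tag{3.3}$$
*in operator norm on both $H$ and $E$.*

*Proof.* Let $\mathcal C$ be the norm closure of the positive multiples of linear parts of gates. It is a semigroup, invariant under conjugation by rotations. Let $\mathcal C_\theta$ be the set of norm limits of $S_{g_n}/A_n$ with
$$\lambda_{g_n}\to\infty,\qquad \log A_n/\log\lambda_{g_n}\to\theta.$$
This set is closed. It is stable under positive scalars and under multiplication by the linear part of a fixed gate. Hence it is a two-sided ideal of $\mathcal C$.

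*Step 1: for $-\frac12<\theta<3$, the set $\mathcal C_\theta$ contains a nonzero finite-rank operator.* Linearize around $t^{-1/2}\bar U(x/\sqrt t)$ on $1\le t\le4$, and then apply $R_2$. By Theorem A, the resulting operator has an eigenvalue of modulus at least $2^{20}$. The energy estimate shows that propagators depend norm-continuously on $U\in L^2_tL^\infty_x$. The eigenvalue is isolated, so a time cutoff gives a gate with $\lambda=2$ and spectral radius above $2^3$.

Replace $U$ by $\beta U$, $0\le\beta\le1$. By (S), the maximum of the spectral radius and $2^{-1/2}$ is continuous in $\beta$. So some $\beta$ gives an operator $S$ of spectral radius $2^\theta$. By (S) again, a subsequence of $S^n/\|S^n\|$ converges to a nonzero finite-rank operator $\Pi_\theta\in\mathcal C_\theta$. Moreover, $\Pi_2=\sum_i[\psi_i,\varphi_i]$ with independent $\psi_i\in\mathcal L$ and nonzero $\varphi_i\in\mathcal L'$.

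*Step 2: $\mathcal C$ contains a rank-one operator.* Consider
$$\mu^3D_\mu S_{g'}\,\Pi_2\,S_g\,r^{-1}R_re^\Delta,$$
and let $r\to0$, then $\mu\to\infty$. Choose $g$ by Lemma 4(3) and then $g'$ by Lemma 4(2). By (3.1) and (3.2), $\mathcal C$ contains an operator
$$\Pi v=\Psi\big(\alpha\,(e^\Delta v)(0)\big),$$
where $\alpha$ is a nonzero linear map from $\mathbb R^3$ to the traceless symmetric matrices.

Let $N=\int_2^\infty G_t\,dt$, and let primes denote derivatives with respect to $|y|^2/2$. Since $-\Delta N=G_2$,
$$e^\Delta\Psi(M)(y)=(G_2'+2N'')\,My+N'''\,(y\cdot My)\,y.$$
The first coefficient equals $(-\frac14+\frac1{10})(8\pi)^{-3/2}<0$ at the origin. It is positive at infinity, because $N''>0$ decays only algebraically. So it vanishes on a sphere. Also $N'''<0$ everywhere.

Choose $y$ on that sphere so that $c\mapsto y\cdot(\alpha c)y$ is not the zero functional. Choose a rotation $O$ with $\alpha O^Ty\ne0$. Apply $\Pi$, then the translation $v\mapsto v(y+\cdot)$, then the conjugate of $\Pi$ by $O$. The product has rank one.

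*Step 3.* Take $\theta\in I$. By Lemma 4(1), we can insert gates so that the product of this rank-one operator with $\Pi_\theta$ has rank one and nonzero trace. A positive multiple of its square is a rank-one projection in $\mathcal C_\theta$.

Let $S_{g_n}/A_n$ converge to this projection. For large $n$, the operator $S_{g_n}$ has a simple real eigenvalue $A_n(1+o(1))$, and the rest of its spectrum has modulus $o(A_n)$. In particular $T>0$. This gives (3.3) on $H$, and smoothing gives it on $E$. ∎

## 4. Computing at negligible cost

Fix a **fast gate** from Proposition 5 with $\theta>1$. Denote its data by $\Phi,S,S^0,Q,\lambda,\Lambda,\psi,\varphi,q$, and enlarge $q<1$ so that $q>\lambda/\Lambda$. By (S), $\psi\in\mathcal L$ and $\varphi\in\mathcal L'$. Choose $g_0$ by Lemma 4(3), and normalize $\varphi,\psi$ so that $m=m(S_{g_0}^*\varphi)$ is a unit vector. Put
$$\chi=\sum_{i\ge0}\Lambda^{-2i-2}S^iQ(\psi).$$
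Now fix $p$ so close to $3$ that
$$q^{1/2}<\big(q^{1/2}\lambda/\Lambda\big)^\gamma. \tag{4.1}$$

In Sections 4–6, $\mathcal A$ is a ball centered at zero in $H^4_\sigma$, and all estimates are uniform in the initial state $a\in\mathcal A$. Every $o(1)$ also requires $|L|\to0$, with no relation between $|L|$ and the other small parameters. Since the durations concerned tend to zero, any such requirement on $|L|$ holds with probability tending to one.

**Lemma 6 (reading).** *Start from $a$ in the frame $(y,r)$. Run $g_0$ and then $k$ fast gates. Let $z$ be the unforced solution from $a$, and let $v_k$ be the final view of $u-z$. As $k\to\infty$ and $\delta=r\Lambda^k\to0$,*
$$v_k=\delta Y\psi+\delta^2Y^2\chi+O(\delta q^k)+o(\delta^2)\ \text{ in }E,\qquad Y=m\cdot a(y)+o(1).$$

*Proof.* Let $v_j$ be the view of $u-z$ after $j$ fast gates. In that frame, $z$ is $O(r\lambda^j)$ in $L^\infty$. By (2.2), $v_0=O(r)$ and $v_{j+1}=\Phi(v_j)+e_j$ with $e_j=O(r\lambda^j)$. So Lemma 3 applies with $\alpha=O(r)$. Define
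$$rY=\langle\varphi,v_0\rangle+\sum_{j<k}\Lambda^{-j-1}\langle\varphi,e_j\rangle.$$
Then $Y=O(1)$, and (3.3) gives $v_j^{\rm lin}=r\Lambda^j(Y\psi+O(q^j))$. Therefore
$$\Phi(v_j)-Sv_j=(r\Lambda^j)^2\big(Y^2Q(\psi)+O(q^j+\delta)\big).$$
Substitution in (2.5) proves the expansion, because $\sum_{j<k}\Lambda^{j-k}q^j\to0$.

To identify $Y$, let $a_r=r\,a(y+r\,\cdot)$ and $b_j=(S^0)^je^\Delta a_r$. By (F1), $z-e^{t\Delta}a=o(1)$ in $L^\infty$. So (2.2) and (2.3) give
$$v_0=S_{g_0}a_r-b_0+o(r),\qquad e_j=Sb_j-b_{j+1}+o(r\lambda^j).$$
Since $S^*\varphi=\Lambda\varphi$, the sum defining $Y$ telescopes:
$$rY=\langle S_{g_0}^*\varphi,a_r\rangle-\Lambda^{-k}\langle\varphi,b_k\rangle+o(r).$$
As $\varphi\in\mathcal L'$, we have $|\langle\varphi,b_k\rangle|\le C\|b_k\|_\infty\le Cr\lambda^k$. Now apply (3.2). ∎

By rotating the gates, we can read $e\cdot a(y)$ for any unit vector $e$. The next lemma isolates the quadratic term.

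**Lemma 7.** *There are a gate $g_1$, a point $y_1$ and a vector $e_1$ such that*
$$e_1\cdot\Phi_{g_1}(s\psi+s^2\chi)(y_1)=s^2+O(s^3).$$

*Proof.* For a given $U$, the first two Taylor coefficients in $s$ solve
$$\partial_t\psi_1=\Delta\psi_1-2B(U,\psi_1),\qquad\partial_t\psi_2=\Delta\psi_2-2B(U,\psi_2)-B(\psi_1,\psi_1),$$
with data $\psi,\chi$. It suffices to make them linearly independent at one point. Suppose instead that $\psi_1\times\psi_2\equiv0$ at the end of every gate. By approximation, this then holds at all times, also for $U$ that is only piecewise smooth in time.

On $(0,1)$ choose $U$ by Lemma 4(2), so that $M=M(\psi_1(1))\ne0$, and set $U=0$ afterwards. For $t>1$, both $\psi_i(t)$ are real analytic, since their Fourier transforms have Gaussian decay.

Fix $t>1$. On $\{\psi_1\ne0\}$ write $\psi_2=h\psi_1$. Switch on a divergence-free test field $U=V$ at time $t$, and compare the right time derivative of $\psi_1\times\psi_2$ with that for $V=0$. At any point $y$ with $c=\psi_1(y)\ne0$, we obtain
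$$c\times B(V,v)(y)=0,\qquad v=\psi_2-h(y)\psi_1.$$

Take a nonzero $e\perp c$, and take $V$ supported away from $y$. Only the pressure contributes at $y$. With $\Gamma=(4\pi|x|)^{-1}$, it follows that $\nabla^2\partial_e\Gamma(x-y)\,v(x)$ is orthogonal to all such $V$. So this field is curl free for $x\ne y$. Blowing up at $y$, we find that $(\nabla h(y)\cdot x)\nabla\partial_c\partial_e\Gamma(x)$ is curl free. That is,
$$\nabla h(y)\times\nabla\partial_c\partial_e\Gamma\equiv0.$$
The function $\partial_c\partial_e\Gamma$ is nonzero and decays at infinity, so $\nabla h(y)=0$.

By analyticity, $\psi_2(t)=h(t)\psi_1(t)$ on all of $\mathbb R^3$. The equations give $B(\psi_1,\psi_1)=-h'\psi_1$. Pairing with $\psi_1$ gives $h'=0$, so $B(\psi_1,\psi_1)=0$ for all $t>1$. By (3.1), $B(\Psi,\Psi)=0$ for $\Psi=\Psi(M)$.

Letting the frequency tend to zero in this identity shows that $\int\Psi\otimes\Psi$ is a multiple of the identity. By Plancherel, this matrix is a positive multiple of
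$$\frac1{4\pi}\int_{S^2}P_kMk\otimes P_kMk\,dk=\frac17M^2+\frac2{105}|M|^2I,\qquad P_k=I-k\otimes k.$$
So the three eigenvalues of $M$ have equal modulus. Their sum is zero, so $M=0$, a contradiction. ∎

A **probe at $y$** is a functional $X(a)=b+e\cdot a(y)$ with $e\ne0$.

A **routine** for $\mathcal A$ is a force $f\in C_c^\infty((0,h)\times\mathbb R^3)$ together with an event $G$ determined by the noise increments on $[0,h]$. On $G$, the regular solution from every $a\in\mathcal A$ must exist up to time $h$, with final state $a^+$ in a fixed ball of $H^4_\sigma$.

The routine is **$\varepsilon$-negligible at $y$** if $f$ is supported within distance $\varepsilon$ of $y$, and
$$h\le\varepsilon,\qquad\|f\|_\varepsilon\le\varepsilon,\qquad\mathbf P(G^c)\le\varepsilon,\qquad\|a^+-a\|_{E_p}\le\varepsilon\ \text{ on }G.$$
All routines below depend on $y$ only by translation.

**Lemma 8 (kick).** *Let $F\in C_c^\infty((0,1)\times\mathbb R^3)$ be divergence free and put $V_0=\int_0^1e^{(1-t)\Delta}F\,dt$. Let $A=1$ or $A=r^{1/2}$. As $r\to0$, the force $Ar^{-2}F(t/r^2,(x-y)/r)$ gives an arbitrarily negligible routine, and*
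$$a^+=a+V+o(1)\ \text{ in }E,\qquad V=AV_0((\cdot-y)/r).$$
*If $A=r^{1/2}$, then $\|a^+-V\|_{H^3}=O(1)$. The vector $V_0(0)$ and the traceless matrix $\nabla V_0(0)$ can be prescribed freely.*

*Proof.* The heat response to this force equals $V$ at time $r^2$. It is $O(A)$ in $E$ and $O(Ar^{-3/2})$ in $H^3$. In either norm, the nonlinear Duhamel term is at most $Cr\sup\|u\|_\infty\sup\|u\|$. This proves the estimates on $a^+$. Also $\|V\|_{E_p}\to0$ and $\|f\|_\kappa=O(r)$.

Concentrating $F$ near $t=1$ shows that the attainable pairs $(V_0(0),\nabla V_0(0))$ form a dense linear subspace of a finite-dimensional space. So all pairs are attained. ∎

**Proposition 9 (computation).** *Let $X$ be a probe at $y$, and let $F$ be a finite composition of squarings and nonconstant affine maps. For every $\varepsilon\in(0,\frac12]$ there are an $\varepsilon$-negligible routine at $y$ and a probe $X'$ within distance $\varepsilon$ of $y$ such that, on $G$,*
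$$|X'(a^+)-F(X(a))|\le\varepsilon\qquad\text{for all }a\in\mathcal A.$$

*Proof.* An affine function of a probe is a probe, and sufficiently negligible routines can be concatenated. So it suffices to treat $F(x)=x^2$. A kick with $A=1$ absorbs the constant term of $X$. After rotating and multiplying by a constant, we may assume $X(a)=m\cdot a(y)$.

Apply Lemma 6 with $r$ chosen so that $\delta=q^{k/2}$. The final scale is $\rho=\delta(\lambda/\Lambda)^k\le\delta^3$, and
$$v_k=\delta Y\psi+\delta^2Y^2\chi+o(\delta^2).$$
Now run $g_1$. The view of $z$ is $O(\rho)=o(\delta^2)$ in $L^\infty$. By (2.2) and Lemma 7, the view $\tilde u$ of the final state satisfies
$$\delta^{-2}e_1\cdot\tilde u(y_1)=X(a)^2+o(1).$$
The left side is the new probe.

The duration is $O(\rho^2)$, the support radius is $O(\rho)$, and $\|f\|_\kappa\le C_\kappa\rho^\kappa$. Finally,
$$\|a^+-a\|_{E_p}\le o(1)+C\delta\rho^{1/2}+C\delta\rho^{-\gamma},$$
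which tends to zero by (4.1). Regularity follows from (F1). ∎

## 5. Scrambling

If the Gaussian part of $L$ is nonzero, write $L=\beta\Sigma+L''$. Here $\Sigma\in H^6_\sigma$ is nonzero, and $\beta$ is a real Brownian motion independent of $L''$. Choose $x_0$ with $\Sigma(x_0)\ne0$, and let $e$ be any unit vector with $e\cdot\Sigma(x_0)\ne0$.

Otherwise we are in the *jump case*. Take $x_0,\xi$ from (N), and let $e$ be any unit vector.

Fix a neighborhood $\mathcal O$ of $x_0$ on which, respectively, $|e\cdot\Sigma(y)|$ is bounded below, or $|\xi\cdot J(y)|\ge\frac c2\|J\|_{H^6}$ for all $J$ in the cone of (N).

**Proposition 10.** *Given $\mathcal A$ and $d,\varepsilon\in(0,\frac12]$, there are an $\varepsilon$-negligible routine at $y$ and a probe $X'$ within distance $\varepsilon$ of $y$ such that $Y(a)=X'(a^+)$ satisfies $|Y(a)|\le2$ on $G$. For $y\in\mathcal O$ and $a,a'\in\mathcal A$, with an absolute constant $C$,*
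$$\mathbf P\big(G,\ |Y(a)-b|\le d\big)\le Cd^{1/4}\quad\text{for all }b\in\mathbb R, \tag{5.1}$$
$$\mathbf P\big(G,\ |Y(a)-Y(a')|\le d\big)\le Cd^{1/4}\quad\text{if }|e\cdot(a-a')(y)|\ge1. \tag{5.2}$$
*In (5.2), both solutions are driven by the same noise.*

*Proof.* Choose $c_1\in(0,1)$ so that $X_0(a)=\frac12+c_1e\cdot a(y)$ lies in $[0.4,0.6]$ on $\mathcal A$. The routine has three parts.

- In the jump case only, apply a kick with $A=r^{1/2}$ and $\nabla(e\cdot V_0)(0)=\xi$.
- Wait without force for a time $h$. Let $X(a)$ be the value of $X_0$ on the resulting state.
- Apply Proposition 9, with error at most $d$, to the Chebyshev polynomial $T_K(x)=\cos(K\arccos x)$, where $K=2^j$. This is the $j$th iterate of $2x^2-1$.

We include in $G$ a bound on the noise that ensures $X(a)\in[0.3,0.7]$. Then $|Y|\le2$. The routine can be made $\varepsilon$-negligible for any $K$.

*Step 1: one noise variable shifts all states almost equally.* We write the noise in the first two parts as a function of a real variable $s$ and of data $\mathcal D$ independent of $s$. We also specify an interval $I$ for $s$.

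Given $\varepsilon_1>0$, we claim that $r$ and $h$ can be chosen so that the following holds for $\mathcal D$ outside an event of probability $\varepsilon_1$. There is $\kappa=\kappa(\mathcal D)$, with $|\kappa|$ bounded below by a positive deterministic constant, such that
$$|X^s(a)-X_0(a)|\le\varepsilon_1,\qquad\left|\frac{X^s(a)-X^{s'}(a)}{\kappa(s-s')}-1\right|\le\varepsilon_1 \tag{5.3}$$
for all $a\in\mathcal A$ and all distinct $s,s'\in I$. Below, time is counted from the start of the wait.

In the Gaussian case, write $\beta_t$ as a Brownian bridge plus $st/\sqrt h$, with $s$ standard normal. Let $I=[-d^{-1/4},d^{-1/4}]$. The difference $v=u^s-u^{s'}$ solves
$$\partial_tv=\Delta v-B(u^s+u^{s'},v)+(s-s')h^{-1/2}\Sigma.$$
As $h\to0$, we have $\sup_{s\in I}|L^s|\to0$ in probability. By (F1) and Duhamel's formula, $v(h)=(s-s')\sqrt h\,(\Sigma+o(1))$ in $H^2$. This gives (5.3) with $\kappa=c_1\sqrt h\,e\cdot\Sigma(y)$.

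In the jump case, take a subset of the cone that is bounded away from zero and has finite $\nu$-measure much larger than $1/h$. With high probability, a jump from this subset occurs during the wait. Conditionally on their number, these jumps have independent sizes and independent uniform times. Let $J$ and $s\in I=(0,h)$ be the size and time of one of them, chosen at random. Let $\mathcal D$ consist of $J$ and all the remaining noise. Again $\sup_{s\in I}|L^s|\to0$ in probability as $h\to0$.

For $s<s'$, the field $v=u^s-u^{s'}-J1_{[s,s')}$ solves
$$\partial_tv=\Delta v-B(u^s+u^{s'},v)+1_{[s,s')}\big(\Delta J-B(u^s+u^{s'},J)\big).$$
Let $\tilde a$ be the state after the kick. For fixed $r$ and $h\to0$, (F1) and Duhamel's formula give
$$v(h)=(s'-s)\big(\Delta J-2B(\tilde a,J)+o(\|J\|_{H^6})\big)\quad\text{in }H^2.$$
By Lemma 8, $\tilde a-V$ is bounded in $H^3$ uniformly in $r$. Moreover $\|V\|_{W^{1,4}}=O(r^{1/4})$, and
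$$2B(V,J)=J\cdot\nabla V-V\cdot\nabla J+2\mathcal P(V\cdot\nabla J).$$
Since $W^{1,4}\subset L^\infty$, it follows that
$$e\cdot\big(\Delta J-2B(\tilde a,J)\big)(y)=-r^{-1/2}\xi\cdot J(y)+O(\|J\|_{H^6}).$$
Choose first $r$ and then $h$ small. This gives (5.3) with $\kappa=c_1r^{-1/2}\xi\cdot J(y)$.

*Step 2: rapid oscillation.* Let $\vartheta(s)=\arccos X^s(a)$ and $\tilde\vartheta(s)=\arccos X^s(a')$. By (5.3), the difference quotients of $\vartheta$ equal $\kappa(\arccos'X_0(a)+O(\varepsilon_1))$, and similarly for $\tilde\vartheta$.

On $[0.4,0.6]$ we have $|\arccos''|\ge0.4$. In case (5.2) we also have $|X_0(a)-X_0(a')|\ge c_1$. Take $\varepsilon_1\ll\min(c_1,d)$. Then $\vartheta$, and in case (5.2) both $\vartheta\pm\tilde\vartheta$, each have difference quotients of one sign, lying within a factor $2$ of each other and bounded away from zero uniformly.

For any such function $\phi$, counting periods shows that, for all large $K$,
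$$\big|\{s\in I:|\sin(K\phi(s)/2+\beta_0)|\le2\sqrt d\}\big|\le C\sqrt d\,|I|\quad\text{for all }\beta_0\in\mathbb R.$$

The event in (5.2) implies $|\cos K\vartheta-\cos K\tilde\vartheta|\le3d$. The event in (5.1) implies $|\cos K\vartheta-\cos\beta_1|\le2d$ for a fixed $\beta_1$. By the identity $\cos x-\cos x'=-2\sin\frac{x+x'}2\sin\frac{x-x'}2$, each event forces $s\notin I$ or places $s$ in one of two sets of the above form. The probability of this is at most $Cd^{1/4}$. ∎

## 6. Writing the result at a prescribed scale

The output of Proposition 10 is stored at an extremely small scale. We now bring it back to a prescribed scale, at a cost independent of the probe. Fix a **slow gate** from Proposition 5 with $0<\theta<\gamma$, and mark its data with the subscript $+$.

**Proposition 11.** *There are constants $C,C_\kappa$ and $\eta_*>0$ with the following property. Let $X$ be any probe at a point $y$, let $\mathcal A$ be any ball, and let $0<\ell,\delta,\eta\le\eta_*$. There are a routine, a final frame of scale $\ell$, and a number $\tilde\delta$ with $\delta\le|\tilde\delta|\le C\delta$, such that:*

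1. *the duration is at most $C\ell^2$, and the force and the final frame are located within $C\ell$ of $y$;*
2. *$\mathbf P(G^c)\le\delta$, and $\|f\|_\kappa\le C_\kappa\ell^\kappa$ for all $\kappa\in(0,\frac12]$;*
3. *on $G\cap\{\ell+\ell^{-1/2}|L|\le\eta\}$, if $a\in\mathcal A$ has $|X(a)|\le2$ and its deviation at scale $\ell$ has $E_p$ norm at most $\eta$, then the final deviation $v$ satisfies*
$$\|v-\tilde\delta X(a)\psi_+\|_E\le C(\delta^2+\eta).$$

*Proof.* After a sufficiently small kick, we may assume $X(a)=A\,Om\cdot a(y)$ with $A>0$ and $O$ a rotation. Let $\psi^O$ be the rotated field $\psi$. By Lemma 4(1) and compactness of the rotation group, there is a gate $g$ from a fixed finite list, with $\lambda_g=1$, such that $c_O=\langle\varphi_+,S_g\psi^O\rangle$ is bounded away from zero.

Run the rotated reading of Lemma 6, then $g$, then $j$ slow gates. Choose $r$ so that $r\lambda^k\lambda_+^j=\ell$, and put
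$$\tilde\delta=r\Lambda^k\Lambda_+^j\frac{c_O}A=\frac{\ell c_O}A\Big(\frac\Lambda\lambda\Big)^k\Big(\frac{\Lambda_+}{\lambda_+}\Big)^j.$$
For large $j$, choose $k$ so that $\delta\le|\tilde\delta|<\delta\Lambda/\lambda$. As $j\to\infty$, we have $k\to\infty$ and $r\Lambda^k\to0$. The event $G$ restricts only the noise during the kick and the reading, whose durations tend to zero. Parts (1) and (2) follow by summing geometric series.

Let $z$ be the unforced solution from $a$, and let $v_i$ be the view of $u-z$ after $i$ slow gates. By Lemma 6,
$$\Lambda_+^jv_0=\tilde\delta\big(X(a)\,c_O^{-1}S_g\psi^O+o(1)\big).$$
By (F2), the view of $z$ during the $i$th slow gate is $O(\eta\lambda_+^{\gamma(i-j)})$ in $L^p+L^\infty$. Thus $v_{i+1}=\Phi_+(v_i)+e_i$, where
$$\sum_{i<j}\Lambda_+^{j-i}\|e_i\|_E\le C\eta\sum_{i<j}(\Lambda_+/\lambda_+^\gamma)^{j-i}\le C\eta.$$
For large $j$, Lemma 3 and (3.3) give $v_j=\tilde\delta X(a)\psi_++O(\delta^2+\eta)$. The total duration is comparable to $\ell^2$, so (F2) shows that the final deviation of $z$ is $O(\eta)$ in $E$. This proves (3). ∎

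## 7. The force

Fix an **attenuating gate** from Proposition 5 with $-\frac12<\theta<0$, and mark its data with the subscript $-$. Thus $\Lambda_-<1$. Choose $y_*$ and the vector $e$ of Section 5 so that $e\cdot\psi_-(y_*)\ne0$.

A large constant $\mu\ge2$ is chosen below. Since $D_\mu^*\varphi_-\neq0$, Lemma 4(1) gives a gate $g_*$, with $\lambda_{g_*}=1$ and force of $L^1_tL^2_x$ norm at most $1$, such that
$$\langle\varphi_-,\zeta\rangle\ne0,\qquad\zeta=D_\mu S_{g_*}\psi_+.$$

Put $d_n=16^{-n}$ and $\delta_n=d_n^2$. Let $k_n$ be the least integer with $\Lambda_-^{k_n}\le\delta_n^2$. Define scales by $\ell_1=1$ and $\ell_n=\mu\lambda_-^{k_n}\ell_{n+1}$. Since $k_n$ is comparable to $n$, for large $n$ we have
$$\ell_n\le e^{-cn^2},\qquad\ell_n/\ell_{n+1}\le e^{Cn}. \tag{7.1}$$

**Stage $n$** starts in a frame of scale $\ell_{n+1}$ and has five steps.

1. Run $g_*$.
2. Wait, that is, run the gate $(0,\mu^2,R_\mu)$.
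3. Run $k_n$ attenuating gates. The scale is now $\ell_n$. Let $a_n$ be the state, and let $y_n$ be the point with frame coordinate $y_*$.
4. Apply Proposition 10 at $y_n$, with the ball $\mathcal A_n$ defined below, $d=d_n$ and $\varepsilon=\ell_n$. Call its output $Y_n$.
5. Apply Proposition 11 to this output, with $\ell=\ell_n$, $\delta=\delta_n$ and $\eta=C\delta_n^2$ for a sufficiently large fixed $C$.

To define $\mathcal A_n$, use Lemma 3, (2.4) and (F1). They give $\alpha_0>0$, independent of $\mu$ and $n$, with the following property for large $n$. If step 3 starts from a deviation of $H^4$ norm at most $\alpha_0$, and $\omega\le\delta_n^{10}$ in each of its frames, then it ends with deviation $O(\delta_n^2)$ in $E$ and with $a_n$ in a deterministic ball of $H^4_\sigma$. This ball is $\mathcal A_n$. Thus each stage is defined, up to translation, without reference to the others.

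Stage $n$ lasts at most $C\ell_n^2$ and moves the frame by at most $C\ell_n$. So we can concatenate the stages in the order $\dots,n_0+2,n_0+1,n_0$, with starting times tending to $0$ and frame centers tending to $x_0$. Let stage $n$ occupy $[t_{n+1},t_n]$, and set $f=0$ after $t_{n_0}$. Then $t_n\le C\ell_n^2$. For large $n_0$, all the $y_n$ lie in $\mathcal O$.

The force is smooth for $t>0$ and has bounded support. For each $\kappa$ and all large $n$, stage $n$ contributes at most $C_\kappa\ell_n^\kappa$ to $\|f\|_\kappa$. So $f$ has the integrability stated in Theorem 1, and $\|f\|_{1/2}\to0$ as $n_0\to\infty$. If $t_n'$ is the end of step 2 of stage $n$, then
$$\|f\|_{L^1(0,t_n';L^2)}\le C_0\ell_{n+1}^{1/2},\qquad\text{with }C_0\text{ independent of }\mu. \tag{7.2}$$

Let $G_n$ be the intersection of the events of steps 4 and 5 with $\{\sup_{t\le t_n}\|L_t\|_{H^6}\le\ell_n^{2/3}\}$. The Lévy–Itô decomposition and Doob's inequality give $\mathbf P(\sup_{s\le t}\|L_s\|_{H^6}>x)\le Ct/x^2$ for $t,x\le1$. Hence
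$$\mathbf P(G_n^c)\le Cd_n. \tag{7.3}$$
By (7.1), on $G_n$ we have $\omega\le\delta_n^{10}$ at all scales between $\ell_{n+1}$ and $\ell_n$, provided $n$ is large.

**Lemma 12.** *One can choose $\mu$, and then $n_0$, so that the following holds for every $n\ge n_0$ and every Leray path on $[0,t_n]$.*

1. *On $G_n$, the path is regular on $[t_n',t_n]$ and $a_n\in\mathcal A_n$. Its deviation at $t_n$ is $\tilde\delta_nY_n\psi_++O(\delta_n^2)$ in $E$.*
2. *On $G_n\cap G_{n+1}$,*
$$e\cdot a_n(y_n)=e\cdot u_0(y_n)+A_n\big(Y_{n+1}+O(\delta_{n+1})\big),$$
*where $A_n$ is deterministic and $|A_n|d_{n+1}\to\infty$.*

*Proof.* (1) By (1.2) with $s=0$, Gronwall's inequality and (7.2),
$$\sup_{t\le t_n'}\|w(t)\|_2+\|\nabla w\|_{L^2(0,t_n';L^2)}\le C\big(C_0\ell_{n+1}^{1/2}+t_n'\big).$$
Pass to the frame of scale $\mu\ell_{n+1}$, in which the wait has length one. Both norms on the left are multiplied by $(\mu\ell_{n+1})^{-1/2}$. So there is a time $s$ in the first half of the wait from which (1.2) holds, and at which the deviation has $H^1$ norm at most $C\mu^{-1/2}+o(1)$ as $n\to\infty$.

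Since $H^1_\sigma\subset E_p$, facts (F2) and (F3) apply from time $s$. The deviation at $t_n'$ therefore has $H^4$ norm at most $C_1\mu^{-1/2}+o(1)$, with $C_1$ independent of $\mu$. Choose $\mu$ so that $C_1\mu^{-1/2}\le\alpha_0/2$, and take $n_0$ large.

The regular solution from $t_n'$ now passes through steps 3–5, by the choice of $\alpha_0$ and Propositions 10 and 11. Here step 4 changes the deviation by at most $\ell_n^{1/2}\le\delta_n^2$ in $E_p$. By (F3), the Leray path equals this regular solution.

(2) By part (1) for stage $n+1$ and (2.4), the deviation at $t_n'$ is $\tilde\delta_{n+1}Y_{n+1}\zeta+O(\delta_{n+1}^2)$. By Lemma 3, the deviation after step 3 is
$$\Lambda_-^{k_n}\big(\tilde\delta_{n+1}Y_{n+1}\zeta_n+O(\delta_{n+1}^2)\big),\qquad\zeta_n=\Lambda_-^{-k_n}S_-^{k_n}\zeta\to\langle\varphi_-,\zeta\rangle\psi_-.$$
Evaluate at $y_*$ and take $A_n=\ell_n^{-1}\Lambda_-^{k_n}\tilde\delta_{n+1}\,e\cdot\zeta_n(y_*)$. By (7.1), $|A_n|d_{n+1}\to\infty$. ∎

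Increase $n_0$ if necessary. For any two Leray paths on $[0,t_n]$ whose noises both lie in $G_n\cap G_{n+1}$, part (2) gives
$$|Y_{n+1}-Y'_{n+1}|>d_{n+1}\quad\Longrightarrow\quad|e\cdot(a_n-a_n')(y_n)|\ge1. \tag{7.4}$$

## 8. Proofs of the main results

### Proof of Theorem 1

Take any martingale Leray solution. Define $Y_n$ by applying the output probe of step 4 to the state at the end of that step. Set $Y_n=0$ if this state is not in $H^4$.

Fix $N>n\ge n_0$, and let $\mathcal G_N=\sigma(L_s-L_{t_N}:s\ge t_N)$. Construct two copies $(L,u,\tau)$ and $(L',u',\tau')$ of the solution that share these increments and are conditionally independent given them.

For $s\ge t_N$, the conditional law given $\mathcal G_N$ of either copy up to time $s$ depends only on the increments in $[t_N,s]$. This is because $L$ is a Lévy process for the filtration of the solution. Two facts follow.

- The two copies are independent up to time $t_N$.
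- For $s\ge t_N$, their joint past up to $s$ is independent of the common increments after $s$.

Put
$$\pi_j=\mathbf P\big(\tau\wedge\tau'\ge t_j,\ |Y_j-Y_j'|\le d_j\big).$$
Independence, Lemma 12(1), (5.1) and (7.3) give $\pi_N\le C2^{-N}$.

Let $n\le j<N$, and suppose $\tau\wedge\tau'\ge t_j$. Outside an event of probability $\pi_{j+1}+Cd_j$, the states $a_j,a_j'$ lie in $\mathcal A_j$, satisfy the conclusion of (7.4), and evolve as regular solutions during step 4. The common noise in that step is independent of $(a_j,a_j')$. So (5.2) gives
$$\pi_j\le\pi_{j+1}+C2^{-j}.$$
Summing, we obtain, uniformly in $N$,
$$\mathbf P(|Y_n-Y_n'|\le d_n)\le\epsilon_n:=C2^{-n}+2\mathbf P(\tau<t_n).$$

Partition $\mathbb R$ into intervals $I$ of length $d_n$. By conditional independence,
$$\mathbf E\sum_I\mathbf P(Y_n\in I\mid\mathcal G_N)^2\le\epsilon_n.$$
The $\sigma$-fields $\mathcal G_N$ increase to $\sigma(L)$, because $L_{t_N}\to0$. Martingale convergence and Fatou's lemma give
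$$\mathbf E\sum_I\mathbf P(Y_n\in I\mid L)^2\le\epsilon_n.$$

If $t_n\le t$, then for given $L$ the variable $Y_n$ is a function of $w|_{[0,t]}$. So the expected sum of the squared masses of the atoms of the conditional law of $w|_{[0,t]}$ is at most $\epsilon_n$. Since $\epsilon_n\to0$, this law is almost surely atomless. For a strong solution it would be a Dirac mass, so no strong solution exists.

The argument uses the force only on an arbitrarily short initial interval. We may therefore add to $f$ any element of $C_c^\infty((0,1)\times\mathbb R^3)$. Since $\|f\|_{1/2}\to0$ as $n_0\to\infty$, the density statement follows. ∎

### Existence of martingale solutions

We recall why the theorem is not vacuous. For each path of $L$, solve Leray's approximate equations, in which the transporting velocity is mollified at scale $1/j$. The solutions $w^j(L)$ are measurable and non-anticipating. Leray's argument [Le] applies pathwise, since $Z$ contributes only lower-order terms. It shows that the sequence is precompact in $C([0,1];H^{-1})$ and that all its limit points are Leray paths.

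The laws of $(L,w^j(L))$ are therefore tight. Their first marginal is fixed, so by the support theorem for Young measures, under any limit law $w$ is almost surely a limit point of $w^j(L)$. Independence of the future increments from the joint past passes to the limit. This gives a global martingale Leray solution.

### Proof of Corollary 2

Suppose $L$ is not a compound Poisson process plus a drift. Then its Gaussian part is nonzero or $\nu$ is infinite. In finite dimensions, finitely many cones of the form in (N) cover the space, by compactness of the unit sphere. So (N) holds, and Theorem 1 applies.

Conversely, let $L$ be compound Poisson with drift $b$. Between its finitely many jumps, (1.1) is the deterministic equation with force $f+b$. For a starting time $s$ and a datum $a\in H$, the limit points of Leray's approximations form a nonempty compact set depending measurably on $(s,a)$. The Kuratowski–Ryll-Nardzewski theorem gives a measurable selection. Follow the selected solution until the next jump, add the jump, and restart. The resulting process is adapted to $L$, and adding the energy inequalities on the successive intervals gives (1.2). ∎

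## References

[ABC1] D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).

[ABC2] D. Albritton, E. Brué, M. Colombo, *Gluing non-unique Navier–Stokes solutions*, arXiv:2209.03530.

[BT] A. Bensoussan, R. Temam, *Équations stochastiques du type Navier–Stokes*, J. Funct. Anal. 13 (1973).

[BJLZ] E. Brué, R. Jin, Y. Li, D. Zhang, *Non-uniqueness in law of Leray solutions to 3D forced stochastic Navier–Stokes equations*, arXiv:2309.09753.

[CWW] R. M. Chen, D. Wang, H. Wang, *Martingale solutions for the three-dimensional stochastic nonhomogeneous incompressible Navier–Stokes equations driven by Lévy processes*, J. Funct. Anal. 276 (2019).

[F] F. Flandoli, *An introduction to 3D stochastic fluid dynamics*, Lecture Notes in Math. 1942, Springer, 2008.

[FG] F. Flandoli, D. Gątarek, *Martingale and stationary solutions for stochastic Navier–Stokes equations*, Probab. Theory Related Fields 102 (1995).

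[GL] B. Gess, R. Lasarzik, *Probabilistically strong solutions to stochastic Euler equations*, arXiv:2601.22073.

[HR] E. Hess-Childs, K. Rowan, *Sharp pathwise nonuniqueness for additive SDEs*, arXiv:2604.23883.

[HZZ1] M. Hofmanová, R. Zhu, X. Zhu, *Global-in-time probabilistically strong and Markov solutions to stochastic 3D Navier–Stokes equations: existence and non-uniqueness*, arXiv:2104.09889.

[HZZ2] M. Hofmanová, R. Zhu, X. Zhu, *Non-uniqueness of Leray–Hopf solutions for stochastic forced Navier–Stokes equations*, arXiv:2309.03668.

[HQSZ] T. Y. Hou, X. Qin, P. Song, W. Zhang, *A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations*, arXiv:2611.06117.

[HWY] T. Y. Hou, Y. Wang, C. Yang, *Nonuniqueness of Leray–Hopf solutions to the unforced incompressible 3D Navier–Stokes equation*, preprint, 2025.

[LR] P. G. Lemarié-Rieusset, *The Navier–Stokes Problem in the 21st Century*, CRC Press, 2016.

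[Le] J. Leray, *Sur le mouvement d'un liquide visqueux emplissant l'espace*, Acta Math. 63 (1934).

[M] E. Motyl, *Stochastic Navier–Stokes equations driven by Lévy noise in unbounded 3D domains*, Potential Anal. 38 (2013).

[Ta] T. Tao, *Finite time blowup for an averaged three-dimensional Navier–Stokes equation*, J. Amer. Math. Soc. 29 (2016).

[Ts] B. Tsirelson, *An example of a stochastic differential equation having no strong solution*, Theory Probab. Appl. 20 (1975).
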